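\documentclass{amsart}
\title{Types for wild tori and the Langlands correspondence for almost all parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newenvironment{prf}{Proof. }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
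\newcommand{\gf}{\mathfrak{g}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\vf}{\mathfrak{v}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\RG}{R\Gamma_{c}}

\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, with no condition on $p$.
We consider supercuspidal types attached to deep generic characters of an elliptic maximal torus, which may be wildly ramified.
We show that the Fargues--Scholze correspondence matches these types bijectively with the parameters attached to such characters.
The resulting packets have the predicted size and formal degrees.
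In particular, if $G$ is semisimple, the image of the correspondence has density one among all discrete parameters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$ and let $G$ be a connected reductive group over $F$.
When $G$ is an inner form of $\GL_N$, all supercuspidal representations of $G(F)$ come from the simple types of Bushnell--Kutzko \cite{BK} and S\'echerre--Stevens \cite{SS}.
For general $G$ there is Yu's construction \cite{Yu}, which starts from tamely ramified tori.
It is exhaustive if $G$ is tame and $p$ does not divide the order of the Weyl group \cite{Fi}.
Mayeux and Yamamoto located the boundary between the two theories.

\begin{thm}[\cite{May}, \cite{Ya}, \cite{MY}]
Let $p$ be odd and let $G$ be an inner form of $\GL_N$.
A supercuspidal representation of $G(F)$ arises from Yu's construction exactly when its simple stratum generates a tamely ramified extension of $F$.
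\end{thm}

Their stated motivation is to unify or generalize the two constructions.
One would like to have types attached to wildly ramified tori in any group, and to know their Langlands parameters.

Fargues--Scholze \cite{FS} attach a semisimple parameter $\varphi_\pi$ to every irreducible representation $\pi$ of $G(F)$.
It is hard to compute, and its expected surjectivity is open in general; see \cite{CF1}.
Cotner--Feng \cite{CF1}, \cite{CF2} compare it with Kaletha's parametrization \cite{Ka} of Yu's representations, and for the non-singular ones they compute it on a subgroup of finite index.
Chen--DeBacker--Tsai \cite{CDT} predict its restriction to the last ramification group.
Constructions for small $p$ are given in \cite{FiS}, \cite{Ta}, \cite{LNY}.
For general $G$ we know of no computation of $\varphi_\pi$ in the literature for the representations attached to a wild torus.
Yet every elliptic torus, tame or wild, accounts for a positive proportion of all discrete parameters (\S\ref{Conseq}).

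In this paper we treat all elliptic tori of all groups.
By restriction of scalars we may take $F=\Q_p$.
Let $T$ be an elliptic maximal torus of $G$ with Lie algebra $\tf$, and let $\iota:{}^LT\to{}^LG$ be an $L$-embedding as in \cite[\S2.6]{LS}.
Let $K_n=\exp(p^n\gf_0)$ be the congruence subgroups of \S\ref{Types}.
An element $X\in\tf^*$ is called generic if it avoids a certain finite set of proper subspaces (Definition \ref{generic}).

\begin{thm}[Theorem \ref{Main1}]\label{intro1}
Let $X\in\tf^*$ be generic, let $M$ be large, and let $r$ be large in terms of $M$.
Let $\Pi$ be the set of irreducible representations of $G(F)$ containing the character $\exp Y\mapsto\psi(p^{-r}X(Y))$ of $K_{r-M}$.
Let $\Theta$ be the set of characters of $T(F)$ which agree with it on $T(F)\cap K_{r-M}$.
\begin{enumerate}
\item There is a bijection $\Pi\to\Theta$, $\pi\mapsto\theta(\pi)$, characterized by $\varphi_\pi\cong\iota\circ\varphi_{\theta(\pi)}$.
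\item Every $\pi\in\Pi$ is compactly induced from a representation $\kappa$ of some $T(F)K_n$.
An open subgroup of $T(F)$, independent of $r$ and $\pi$, acts on $\kappa$ by $\theta(\pi)$.
If $\kappa$ is twisted by a character $\chi$ of $T(F)$ trivial on this subgroup, then $\theta(\pi)$ is multiplied by $\chi$.
\end{enumerate}
\end{thm}

The isomorphism in (1) is $\hat G$-conjugacy on the whole Weil group.
Varying the embedding of $T$, we obtain packets.
We write $S_\varphi$ for the centralizer of $\varphi$ in $\hat G$.

\begin{thm}[Theorem \ref{Main2}]\label{intro2}
Let $\theta\in\Theta$ and $\varphi=\iota\circ\varphi_\theta$.
Theorem \ref{intro1} yields distinct supercuspidal representations $\pi$ of $G(F)$ with $\varphi_\pi\cong\varphi$, one for each character of the finite abelian group $S_\varphi/Z(\hat G)^{W_F}$.
If $G$ is semisimple, each has formal degree $|\gamma(0,\Ad\circ\varphi,\psi)|/|S_\varphi|$, as conjectured in \cite{HII}.
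\end{thm}

\begin{cor}[Corollary \ref{density}]
Let $G$ be any semisimple group over a $p$-adic field.
Among the discrete parameters of $G$ of depth at most $r$, the proportion of those to which Theorem \ref{intro2} applies tends to $1$ as $r\to\infty$.
In particular, almost every discrete parameter is the Fargues--Scholze parameter of a supercuspidal representation of $G(F)$.
\end{cor}

We do not reach the remaining parameters, and we do not show that no further representation has parameter $\varphi$.
The bounds on $M$ and $r$ are not effective.
We prove that the matching of $\kappa$ with $\theta(\pi)$ is bijective and equivariant, but we give no closed formula for it; this would be a wild analogue of the rectifiers of \cite{BH}.

The construction of the representations is an instance of Howe's Kirillov theory \cite{Ho}, and in the tame case it is close to Adler's \cite{Ad}.
What is new is the determination of their parameters.
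We use stationary phase near a CM point of a space of local shtukas.
For Lubin--Tate spaces, the study of such neighborhoods and the injection of their cohomology go back to Boyarchenko--Weinstein \cite{BW} and Mieda \cite{Mi}.
We do not compute any reduction of an affinoid.
Instead we show that, after rescaling, the neighborhood is described by one Gaussian sheaf which does not depend on $r$.
We study this sheaf by Fourier analysis in the manner of Ramero \cite{Ra} and Ansch\"utz--Le Bras \cite{ALB}.

The paper is arranged as follows.
In \S\ref{Types} we construct the types, and in \S\ref{FSrecall} we recall the results of Fargues--Scholze that we need.
The Gaussian sheaf is studied in \S\ref{Gauss} and compared with local shtukas in \S\ref{Near}.
In \S\ref{Deep} we deduce the restriction of $\varphi_\pi$ to a fixed open subgroup of wild inertia.
In \S\ref{Twist} we pass to the whole Weil group, by a variant of the excursion operators of V.~Lafforgue \cite{La}.
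Packets, formal degrees and density are treated in \S\ref{Conseq}.
\bigbreak

\noindent{\bfseries Notation}\quad
From now on $F=\Q_p$.
This loses nothing, since $\pi\mapsto\varphi_\pi$ is compatible with restriction of scalars \cite[Theorem I.9.6]{FS}.
We fix a character $\psi$ of $F$ with kernel $\Z_p$.
For a finite extension $E/F$, let $W_E\supset P_E$ be the Weil group and the wild inertia group.
The letter $\Gamma$ denotes an open subgroup of $P_F$ which is normal in $W_F$.
The parameter of a character $\theta$ of a torus is $\varphi_\theta$.
Representations are smooth.
The letter $c$ denotes a constant which may change from line to line; it never depends on the integers called $a,e,i,j,m,n,M$.

\section{Toral types}\label{Types}

\subsection{Generic elements}
We fix an elliptic maximal torus $T\subset G$ and a finite Galois extension $E/F$ which splits it.
Let $\Omega$ be the absolute Weyl group.
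We write $\gf=\tf\oplus\vf$ as a $T$-module, with projection $Y\mapsto Y_\tf$, and we regard $\tf^*$ as the annihilator of $\vf$.
Choose a $T(F)$-stable lattice $\gf_0=\tf_0\oplus\vf_0$ with $[\gf_0,\gf_0]\subset p^2\gf_0$, so small that $\exp$ identifies it, under the Campbell--Hausdorff law, with an open subgroup of $G(F)$.
We put $K_n=\exp(p^n\gf_0)$ and $T_n=\exp(p^n\tf_0)$.
The dual lattices are $\gf_0^*$ and $\tf_0^*$.

Fix a Euclidean norm on $X_*(T)\otimes\mathbb R$ invariant under $\Omega$ and $\Gal(E/F)$, and a basis $e_1,\ldots,e_s$ of $X_*(T)$.
Fix $R$ such that the coroots and the elements $\sum n_ke_k$ with $0\le n_k\le|\Omega|$ have norm at most $R/2$.

\begin{defn}\label{generic}
An element $X\in\tf^*$ is generic if $X(d\lambda)\ne0$ for all $\lambda\in X_*(T)$ with $0<|\lambda|\le2R$.
\end{defn}

We fix a generic $X$. It is regular.
Replacing $X$ by $pX$ and $r,M$ by $r+1,M+1$ if necessary, we may assume $r=2m$ in Theorem \ref{intro1}.
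We keep the notation $\Pi,\Theta$ of that theorem.
A statement holds \emph{eventually} if it holds for all large $M$ and all $m$ large in terms of $M$.
The bounds may depend on data fixed earlier.
For $\theta\in\Theta$ choose $X_\theta\in X+p^M\tf_0^*$ with $\theta(\exp Y)=\psi(p^{-2m}X_\theta(Y))$ for $Y\in\tf_0$.

\begin{lem}\label{slice}
Let $M$ be large, let $a\ge M$, and let $X',X''\in X+p^M\tf_0^*$.
\begin{enumerate}
\item $X'+p^a\gf_0^*\subset\Ad^*(K_{a-c})(X'+p^a\tf_0^*)$.
\item If $g\in G(F)$ and $\Ad^*(g)X'=X''$, then $g\in T(F)$.
\end{enumerate}
\end{lem}

\begin{prf}
As $X$ is regular, the map $\vf\times\tf^*\to\gf^*$, $(v,Z)\mapsto\Ad^*(\exp v)Z$, is a local isomorphism at $(0,X)$.
So an element of $X'+p^a\gf_0^*$ has a preimage with $v\in p^{a-c}\vf_0$ and $Z$ near $X$.
The restriction of $\Ad^*(\exp v)Z$ to $\tf$ differs from $Z$ by terms of order two in $v$, whence (1).
In (2), $g$ normalizes $T$, and its image in $\Omega$ moves $X$ by at most an element of $p^M\tf_0^*$.
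This image is therefore trivial.
\end{prf}

\subsection{$\theta$-vectors}
Fix $j_0\ge0$ with $X(p^{2j_0}\tf_0)\subset\Z_p$.
For $j\ge j_0$ and $\theta\in\Theta$, the formula $\exp Y\mapsto\psi(p^{-2m}X_\theta(Y))$ defines a character of $K_{m+j}$ normalized by $T(F)$.
Together with $\theta$ it defines a character $\hat\theta$ of $T(F)K_{m+j}$.

\begin{defn}
A $(\theta,j)$-vector in a representation of $G(F)$ is a nonzero vector on which $T_{3j}K_{m+j}$ acts by $\hat\theta$.
\end{defn}

A $(\theta,j)$-vector is a $(\theta,j')$-vector for $j'\ge j$.
The group involved is pro-$p$, so the definition also makes sense over $\bar{\mathbb F}_\ell$ for $\ell\ne p$, as does Lemma \ref{heis} below.

\begin{lem}\label{exhaust}
Fix $j\ge j_0$. Eventually, every irreducible representation with a $(\theta,j)$-vector, $\theta\in\Theta$, lies in $\Pi$, and every $\pi\in\Pi$ has a $(\theta,j_0)$-vector for some $\theta\in\Theta$.
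\end{lem}

\begin{prf}
The first claim holds as $K_{2m-M}\subset K_{m+j}$.
Let $\pi\in\Pi$.
The group $K_{m+j_0}/K_{2m+2j_0}$ is abelian, so $\pi$ contains a character $\exp Y\mapsto\psi(p^{-2m}Z(Y))$ of $K_{m+j_0}$ with $Z\in X+p^M\gf_0^*$.
By Lemma \ref{slice} we may assume $Z\in X+p^M\tf_0^*$.
The eigenspace is then $T(F)$-stable and finite-dimensional, and we take a $T(F)$-eigenvector in it.
\end{prf}

\subsection{Heisenberg representations, compact induction}
Let $\cH=\vf\times\tf$ with the law
\[
(v,u)(v',u')=(v+v',\,u+u'+\tfrac12[v,v']_\tf),
\]
and let $\cH_e=p^e\vf_0\times p^e\tf_0$ for $e\ge0$.
We put $X_i=p^{-2i}X$ and $\rf_i=\{v\in\vf\mid X_i([v,\vf_0])\subset\Z_p\}=p^{2i}\rf_0$.
For large $i$ we have $\rf_i\subset p\vf_0$, and $\cH_0$ has a unique irreducible representation $\eta_i$ on which $\tf_0$ acts by $\psi\circ X_i$ and $\rf_i$ acts trivially.
Its dimension is $[\vf_0:\rf_i]^{1/2}$.

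We put $K'_{n,e}=\exp(p^{n+e}\vf_0+p^{2n+e}\tf_0)$ and $K'_n=K'_{n,0}$.
For $n\ge e$, the Campbell--Hausdorff formula shows that $\exp(p^nv+p^{2n}u)\mapsto(v,u)$ induces an isomorphism
\begin{equation}\label{quot}
K'_n/K'_{n,e}\cong\cH_0/\cH_e .
\end{equation}
Conjugation by $T_e$ is trivial on this group.

\begin{lem}\label{heis}
There is $c$ with the following property.
Fix $j\ge j_0$, $i\ge j+c$ and $e\ge\max(2i+c,3j)$, and put $n=m-i$.
Eventually, any $(\theta,j)$-vector generates under $K'_n$ a multiple of $\eta_i$, via (\ref{quot}), and $T_e$ acts on this space by $\theta$.
\end{lem}

\begin{prf}
Choose $c$ so that $X_i(p^e\tf_0)\subset\Z_p$ and $p^e\vf_0\subset\rf_i\subset p^{i+j}\vf_0$.
The vector is fixed by the normal subgroup $K'_{n,e}$ and by $\exp(p^n\rf_i)$, and $T_e$ acts on it by $\theta$.
Both $\exp(p^n\rf_i)$ and $T_e$ commute with $K'_n$ modulo $K'_{n,e}\cdot\ker(\theta|_{T_{2n}})$, so they act in the same way on the whole span.
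Finally $\theta(\exp p^{2n}u)=\psi(X_i(u))$ for $u\in\tf_0$ once $M\ge2i$.
\end{prf}

\begin{prop}\label{induce}
Fix a large $j$. There is $i$ such that eventually the following holds for $\theta\in\Theta$, with $n=m-i$ and $J=T(F)K_n$.
\begin{enumerate}
\item The irreducible representations $\kappa$ of $J$ with a $(\theta,j)$-vector form one orbit under twisting by characters of $J/T_{3j}K_n=T(F)/T_{3j}$. The group $T_{3j}$ acts on them by $\theta$.
\item The representations $\cInd_J^{G(F)}\kappa$ are irreducible and supercuspidal. They are all the irreducible representations of $G(F)$ with a $(\theta,j)$-vector.
\end{enumerate}
\end{prop}

\begin{prf}
Take $i=j+c$, with $c$ large enough for Lemmas \ref{slice} and \ref{heis}.
As $j$ is large we may take $e=3j$.
By Lemma \ref{heis}, exactly one irreducible representation of $J'=T_{3j}K_n$ has a $(\theta,j)$-vector, and so it is normalized by $J$.
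If $\kappa,\kappa'$ lie over it, the abelian group $J/J'$ has an eigenvector in $\Hom_{J'}(\kappa,\kappa')$. This gives (1).

The restriction of $\kappa$ to $K_{m+j}$ is a sum of $J$-conjugates of $\hat\theta$.
If $g$ intertwines $\hat\theta|_{K_{m+j}}$, the coset $X_\theta+p^{m-j}\gf_0^*$ meets its $g$-conjugate, and then $g\in J$ by Lemma \ref{slice}.
Hence the intertwining of $\kappa$ is $J$, and $\cInd\kappa$ is irreducible and supercuspidal.
The last claim follows from Frobenius reciprocity.
\end{prf}

\section{Parameters by Fargues--Scholze}\label{FSrecall}

\subsection{Coefficients}
We fix $\iota:{}^LT\to{}^LG$ and view $\hat T$ in $\hat G$.
For $\lambda\in X_*(T)=X^*(\hat T)$, let $V_\lambda$ be the irreducible representation of $\hat G$ with extremal weight $\lambda$, and let $v_\lambda$ be a nonzero vector of weight $\lambda$.
Let $\mathcal B$ be the finite set of Galois conjugates of the $\pm e_k$.

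\begin{lem}\label{PRV}
For all large primes $\ell$ the following holds.
If $\lambda_1,\ldots,\lambda_l\in\mathcal B$ have sum zero, there is a $\hat G$-invariant linear form on $\bigotimes V_{\lambda_k}$ over $\Z_\ell$ which is nonzero modulo $\ell$ on the line of $\bigotimes v_{\lambda_k}$.
\end{lem}

\begin{prf}
In characteristic zero, $V_{\lambda+\lambda'}$ occurs in the submodule of $V_\lambda\otimes V_{\lambda'}$ generated by $v_\lambda\otimes v_{\lambda'}$ \cite[Theorem 2.10]{Ku}.
So some $\hat G$-map sends $v_\lambda\otimes v_{\lambda'}$ to $v_{\lambda+\lambda'}$, and by iteration the form exists over $\Q$.
By Gordan's lemma, every zero-sum family in $\mathcal B$ is a disjoint union of zero-sum families from a finite list.
Hence only finitely many $\ell$ have to be excluded.
\end{prf}

By \cite[Theorem 1.1]{Sc2}, $\varphi_\pi$ does not depend on the auxiliary prime $\ell\ne p$ or on the isomorphism $\bar\Q_\ell\cong\C$.
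We take $\ell$ as in Lemma \ref{PRV} and such that the $V_\lambda$ with $|\lambda|\le R$ stay irreducible modulo $\ell$.
We also take it prime to $|\pi_0(Z(G))|$ and to the order of the profinite group $T(F)/Z(G)^\circ(F)$.
We put $\Lambda=\bar{\mathbb F}_\ell$, and we use the \'etale six functors of \cite{Sc1}.

\subsection{Hecke operators}\label{hecke}
Let $C$ be the completed algebraic closure of $F$.
We work with v-sheaves over $\Spd C$, and $\infty$ denotes the corresponding divisor on the Fargues--Fontaine curve.
For basic $b$, let $\cE_b$ be the $G$-bundle and $i_b:[*/G_b(F)]\to\Bun_G$ the open immersion.
Let $\Sht(b,b')$ be the space of isomorphisms $\cE_b\to\cE_{b'}$ outside $\infty$ which are meromorphic along $\infty$.
We use the following facts from \cite[\S\S IX.2--IX.5, Theorem I.10.1]{FS}.

(a) A representation $V$ of $\hat G$ gives an endofunctor $T_V$ of $D_{\text{\'et}}(\Bun_G,\Lambda)$ with an action of $W_E$.
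This is an action of $W_F$ if $V$ is a representation of $\hat G\rtimes\Gal(E/F)$.
The stalk of $T_VA$ at $\cE_{b'}$ is $R\Gamma(\Gr,q^*A\otimes S_V)$.
Here $\Gr$ classifies modifications of $\cE_{b'}$ at $\infty$, the map $q$ gives the modified bundle, and $S_V$ is the Satake sheaf.
The space $\Sht(b,b')$ is the natural $G_b(F)$-torsor over $q^{-1}([*/G_b(F)])$.
Extension by zero gives a pairing
\[
H^*_c(\Sht(b,b'),S_V)\otimes_{G_b(F)}H^*(i_b^*A)\to H^*(i_{b'}^*T_VA),\qquad\zeta\otimes y\mapsto\zeta y,
\]
equivariant for $G_{b'}(F)$ and for the Weil group.
We say that $\zeta$ is supported in an open subspace $\cN$ if it comes from $H^*_c(\cN,S_V)$.

(b) We have $T_{V_l}\cdots T_{V_1}=T_{V_1\otimes\cdots\otimes V_l}$, by convolution of Satake sheaves.
So an invariant form $\beta$ on $\bigotimes V_k$ gives a map $\beta:T_{V_l}\cdots T_{V_1}A\to A$.
Let $b_0=b_l=1$ and let $\zeta_k$ be supported in $\cN_k\subset\Sht(b_{k-1},b_k)$.
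Then $\beta(\zeta_l\cdots\zeta_1y)=hy$, where $h\in C_c^\infty(G(F),\Lambda)$ does not depend on $A$ or $y$.
If composition maps $\prod\cN_k$ into an open subspace $\cN\subset\Sht(1,1)$, then $h$ is supported in $\cN\cap G(F)$.
Indeed the convolution of the $\zeta_k$ is supported in $\cN$, and $\beta$ maps it to $H_c^*(\cN,S_{\mathbf1})=C_c^\infty(\cN\cap G(F),\Lambda)$.

(c) Perfect complexes on the stack of parameters over $\bar\Z_\ell$ act on the compact objects of $D_{\text{\'et}}(\Bun_G,\Lambda)$, and hence on all objects.
The vector bundle defined by $V$, with its Weil group action, acts by $T_V$.
Let $\pi=\cInd\kappa$ be irreducible, where $\kappa$ has finite image.
Let $\bar\pi$ be the compact induction of a reduction of $\kappa$ modulo $\ell$, and put $A_\pi=i_{1!}\bar\pi$.
A function $f$ on the stack acts on $A_\pi$ by the reduction of $f(\varphi_\pi)$.
In particular $A_\pi$ is supported on the connected component of $\varphi_\pi$.
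On a connected component, the restriction of the parameter to $P_F$ is constant up to conjugacy \cite{DHKM}.

We also use that $\varphi_\pi$ is the usual parameter for tori, and is compatible with twisting and with central characters \cite[Theorem I.9.6]{FS}.

\subsection{Toral points}
As $T$ is elliptic, every $b\in B(T)$ is basic in $G$, and $T$ is an elliptic maximal torus of $G_b$.
We write $\gf_b=\tf\oplus\vf_b$.
Since $\vf_b\cong\vf$ as a $T$-module, we can set up \S\ref{Types} for $G_b$ with the same $\tf_0$.
This gives groups $K_{b,n}$ and a notion of $(\theta,j)$-vector.

Apply (a) to the group $T$ and to $\lambda\in X^*(\hat T)$.
Given $b\in B(T)$, there is a unique $b'$ such that the support of $S_\lambda$ in $\Sht_T(b,b')$ is nonempty, and this support is a $T(F)$-torsor.
We call a $C$-point $z$ of it a \emph{toral point of type $\lambda$}, and we view it in $\Sht(b,b')$.
Define $\rho_\lambda:P_E\to T(F)$ by $w(z)=z\rho_\lambda(w)$.
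The compatibility for tori says that
\begin{equation}\label{torus}
\chi\circ\rho_\lambda=\lambda\circ\varphi_\chi|_{P_E}
\end{equation}
for all characters $\chi$ of $T(F)$.
So, up to sign, $\rho_\lambda$ is $N_{E/F}\circ\lambda$ composed with the reciprocity map.

\section{Gaussian sheaves}\label{Gauss}

\subsection{Lattices in period sheaves}
Let $B^+\subset B$ be the sheaves $B_{\mathrm{dR}}^+\subset B_{\mathrm{dR}}$, and let $B_e\subset B$ be the sheaf of meromorphic functions on the curve which are regular outside $\infty$.
(The subscript is part of this traditional name.)
We have the fundamental exact sequence of v-sheaves
\begin{equation}\label{fund}
0\to\Q_p\to B_e\to B/B^+\to0 .
\end{equation}
Let $\cA=W_{\mathfrak o_E}(\mathcal O^{\flat+})\subset B^+$, and let $\xi$ generate the kernel of $\cA\to\mathcal O^+$.

A \emph{ball} is a sheaf of groups with a finite normal series whose quotients are the closed unit disc $\mathcal O^+$.
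If $f$ is a torsor under a ball, it has geometrically connected fibers, and the trace map gives $Rf_!\Lambda\cong\Lambda(-d)[-2d]$, where $d$ is the length of the series.
The group $\xi^{-k}\cA/\xi^{k'}\cA$ is a ball.
It is quasicompact and open in $\xi^{-k}B^+/\xi^{k'}B^+$, and its multiples by powers of $p$ exhaust this group and have intersection zero.

A family of sections of $B$ is $O(p^n)$ if there are $k$ and constants $c_{k'}$ such that it lies, v-locally, in $p^{n-c_{k'}}\xi^{-k}\cA+\xi^{k'}B^+$ for every $k'$.
Bounded means $O(1)$.
Quasicompact families are bounded.
By (\ref{fund}) and quasicompactness, a polar part which is $O(p^n)$ lifts v-locally to a section of $B_e$ which is $O(p^n)$.

Pushing out (\ref{fund}) along $\psi$ gives a rank one local system on $B/B^+$.
We write $\cL(x)$ for its pullback along a map $x$.
Then $\cL(x+x')=\cL(x)\otimes\cL(x')$, and $\cL(x)$ is trivial if $x$ lifts to $B_e$.
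For each $k$, it is also trivial on $p^c\xi^{-k}\cA/\cA$, since a trivialization at $0$ spreads out.

We will use the following averaging principle.
Let a group $H$ with $\RG(H,\Lambda)\ne0$ act on $Y$.
\emph{If the pullback of a sheaf $\cF$ along the orbit map $H\to Y$ of every geometric point has $\RG=0$, then $\RG(Y,\cF)=0$.}
Indeed, the cohomology of the pullback of $\cF$ along the action $H\times Y\to Y$ vanishes by base change, and it equals $\RG(H,\Lambda)\otimes\RG(Y,\cF)$.
Here geometric points may have any rank.

\begin{lem}\label{fourier}
For each $k\ge1$ there is $c$ such that $\RG(\xi^{-k}\cA/\cA,\cL(y\,\cdot))=0$ for every geometric point $y$ of $B^+/\xi^k$ outside $p^{-c}\cA/\xi^k$.
\end{lem}

\begin{prf}
For $k=1$, the torsor (\ref{fund}) modulo $\Z_p$ is, up to a scalar, the covering of the affine line by the logarithm.
This restricts to a $\mu_p$-torsor from the closed disc of radius $|p|^{1/(p-1)}$ around $1$ to the closed disc of the same radius around $0$.
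Both discs have one-dimensional $\RG$, so $\cL$ has $\RG=0$ on the latter.
Averaging over this disc proves the case $k=1$.

Let $k>1$.
If $y\bmod\xi$ lies outside $p^{-c_1}\mathcal O^+$, where $c_1$ is the constant for $k=1$, average over $\xi^{-1}\cA/\cA$.
Otherwise write $y=y_0+\xi y_1$ with $y_0\in p^{-c_1}\cA$.
On a fixed subgroup $p^{c_2}\xi^{-k}\cA/\cA$ the sheaf $\cL(y_0\,\cdot)$ is trivial.
There $\cL(y\,\cdot)$ is the pullback of $\cL(y_1\,\cdot)$ along multiplication by $\xi$, which is a torsor under a ball.
We conclude by induction and averaging.
\end{prf}

\subsection{The Heisenberg torsor}
Until the end of \S\ref{Near} we fix a toral point $z\in\Sht(b,b')$ of type $\lambda$, and we write $G$ for $G_b$.
The points of $\Sht(b,b')$ are the $zg$ with $g\in G(B_e)$, and the map to $\Gr$ is $zg\mapsto gG(B^+)$.
Let $\nu(\xi)$ be the relative position of $z$; thus $\nu=\pm\lambda$, according to conventions.
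The Schubert cell which is open in the support of $S_{V_\lambda}$ is the orbit of the origin under $G'^+=\nu(\xi)^{-1}G(B^+)\nu(\xi)$.
On it, $S_{V_\lambda}$ is constant of rank one, up to shift.
We have $G_{b'}(F)=G(B_e)\cap G'^+$.

An element $(t,w)\in T(F)\times P_E$ acts by $g\mapsto\tau w(g)$, where $\tau=t\rho_\lambda(w)$.
We call $g\mapsto\tau w(g)\tau^{-1}$ the \emph{twisted action}.
It also acts on the objects below.

For a root $\alpha$ put $k_\alpha=\langle\alpha,\nu\rangle$, and let $(E_\alpha)$ be a Chevalley system over $E$.
We put
\[
\Xi=\vf\otimes B^+,\quad\Xi'=\bigoplus_\alpha\xi^{-k_\alpha}B^+E_\alpha,\quad
\cP=(\Xi+\Xi')/\Xi,\quad\cP'=(\Xi+\Xi')/\Xi',
\]
and $\cV=(\vf\otimes B_e)\cap(\Xi+\Xi')$.
The lattices $\Xi,\Xi'$ define the $\vf$-parts of the adjoint bundles of $\cE_b,\cE_{b'}$.
These are trivial, with sections $\vf$ and $\vf'=\vf_{b'}$.
Hence we have exact sequences
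\begin{equation}\label{twoseq}
0\to\vf\to\cV\to\cP\to0,\qquad0\to\vf'\to\cV\to\cP'\to0 .
\end{equation}

For $f\in\Xi+\Xi'$, let $f_+$ be its component along the roots with $k_\alpha>0$.
We put $\langle f,h\rangle=X([f_+,h])\in B/B^+$.
This pairing factors through $\cP\times\cP'$.
There it is a direct sum of multiplication pairings $\xi^{-k}B^+/B^+\times B^+/\xi^k\to B/B^+$, scaled by the nonzero constants $X(d\alpha^\vee)$.
For $f,h\in\cV$, the difference $\langle f,h\rangle-\langle h,f\rangle$ is the class of $X([f,h])\in B_e$.
So $Q(f)=\frac12\langle f,f\rangle$ satisfies
\begin{equation}\label{polar}
\cL(Q(f+h))\cong\cL(Q(f))\otimes\cL(Q(h))\otimes\cL(\langle h,f\rangle),
\end{equation}
and likewise after multiplying $Q$ and the pairing by $p^{-2i}$.

Define
\[
\cS=\{(f,s)\in\cV\times(\tf\otimes B_e)\mid s\equiv\tfrac12[f_+,f]_\tf\bmod\tf\otimes B^+\}.
\]
This is an $\cH$-torsor over $\cP$, for the action $(f,s)(v,u)=(f+v,s+u+\frac12[f,v]_\tf)$.
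Fix $k_0\ge1$ with $k_0\ge k_\alpha$ for all $\alpha$, and put
\[
\tilde D=\bigoplus_{k_\alpha>0}p^{c}\xi^{-k_\alpha}(\cA/\xi^{k_0})E_\alpha .
\]
Let $D$ be its image in $\cP$.
We take $c$ so large that the \'etale map $\cS/\cH_0\to\cP$ has a section over $D$ through the origin.
The section is unique, because $D$ is connected.
It defines a quasicompact open $\cH_0$-torsor $\cS_0\subset\cS$ over $D$, stable under the twisted action.
The image $\cV_0$ of $\cS_0$ in $\cV$ is a subgroup, again by uniqueness, and it is an extension of $D$ by $\vf_0$.

\begin{defn}
The Gaussian sheaf $\cG_i$ is the local system on $D$ attached to $\cS_0$ and $\eta_i$.
We put $H_i=H_c^*(D,\cG_i)$.
\end{defn}

If $\eta_i$ is trivial on $\cH_e$, the pairs $(t,w)$ with $\tau\in T_e$ act on $H_i$ by the twisted action.
The pullback of $\cG_i$ to $\cV_0$ is a multiple of $\cL(p^{-2i}Q)$.

\subsection{Stationary phase}
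Let $D^0$ be the union of the finitely many cosets of $p^{k_0}D$ in $D$ which meet the image of $\vf'$.
Let $D^*$ be the complement in $D$ of the closure of $D^0$.

\begin{prop}\label{phase}
For all large $i$, the following assertions hold.
\begin{enumerate}
\item $\RG(D^*,\cG_i)=0$.
\item $H_i\ne0$.
\item An open subgroup of $T(F)$ acts trivially on $H_i$, and an open subgroup of $P_E$ fixes a nonzero vector of $H_i$.
\end{enumerate}
\end{prop}

\begin{prf}
We first claim that, for $a,i\in\Z$ and a geometric point $f$ of $\cV$,
\begin{equation}\label{vanish}
\RG\bigl(p^a\cV_0,\cL(p^{-2i}\langle\,\cdot\,,f\rangle)\bigr)=0\quad\text{unless}\quad f\in\vf+\vf'+p^{2i-a-c}\cV_0 .
\end{equation}
The direct image of $\Lambda$ along $p^a\cV_0\to p^aD$ is a sum over the characters of $p^a\vf_0$.
Each of them has the form $\psi(X_i([\,\cdot\,,v]))$ with $v\in\vf$, and gives the sheaf $\cL(p^{-2i}\langle\,\cdot\,,v\rangle)$.
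So by Lemma \ref{fourier} the cohomology vanishes unless the image of some $f+v$ in $\cP'$ is $O(p^{2i-a})$.
The image of $\cV_0$ in $\cP'$ is open by (\ref{twoseq}), and the claim follows.

We show (1).
The sheaf $\cG_i$ is a direct summand of the direct image of its pullback to $\cV_0$.
So it suffices to treat $\cL(p^{-2i}Q)$ on the preimage $\cV^*$ of $D^*$ in $\cV_0$.
Take $a=i+c$ such that $\cL(p^{-2i}Q)$ is trivial on $p^a\cV_0$.
For large $i$, the group $p^a\cV_0$ acts on $\cV^*$ by translation, and no point of $\cV^*$ lies in the exceptional set of (\ref{vanish}).
Now apply (\ref{polar}) and the averaging principle.

To show (2), we first prove that $\RG(\cV,\cL(Q))\ne0$.
By (\ref{polar}) and the K\"unneth formula,
\[
\RG(\cV,\cL(Q))\otimes\RG(\cV,\cL(-Q))=\RG(\cV,\cL(Q)\otimes\cF),
\]
where $\cF$ has stalk $\RG(\cV,\cL(\langle\,\cdot\,,f\rangle))$ at $f$.
Letting $a\to-\infty$ in (\ref{vanish}), we see that $\cF$ is supported on the closed, locally profinite subset $\vf+\vf'$.
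Its stalk at $0$ is nonzero, since the $\vf$-coinvariants of $\RG(\cV,\Lambda)$ are $\RG(\cP,\Lambda)$.
A nonzero complex on a locally profinite set has nonzero $\RG$, as required.

Let $\omega=\cInd_\tf^\cH(\psi\circ X)$, and let $\cG_\omega$ be the sheaf on $\cP$ attached to $\cS$ and $\omega$.
It is the $!$-direct image of $\cL(Q)$, so $\RG(\cP,\cG_\omega)\ne0$.
The dilation $(f,s)\mapsto(p^{-i}f,p^{-2i}s)$ carries $\cS_0$ to a torsor over $p^{-i}D$ under $p^{-i}\vf_0\times p^{-2i}\tf_0$.
These torsors increase with $i$, and so do the spaces of $p^i\rf_0$-fixed vectors in $\omega$, which exhaust $\omega$.
Undoing the dilation, the $i$th space becomes a multiple of $\eta_i$.
Thus $H_c^*(\cP,\cG_\omega)$ is the colimit of a sequence whose $i$th term is a direct sum of copies of $H_i$.
This proves (2).

The action of the Galois group on $H_i$ is smooth, because $H_i$ is the stalk of an \'etale sheaf on the quotient of $\Spd C$ by an open subgroup of $P_E$.
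The connected groups $\mathbb T_a=p^a\tf_0\otimes\cA/\xi^{k_0}$ act on $D$ through $\exp\circ\operatorname{ad}$, and they shrink to a point.
For large $a$, the two pullbacks of $\cG_i$ to $\mathbb T_a\times D$ are therefore isomorphic, by an isomorphism which is the identity at $0$.
After increasing $a$, it agrees over $T_a$ with the given equivariant structure.
It induces an automorphism of the constant sheaf $H_i$ on $\mathbb T_a$, which is the identity by connectedness.
Hence $T_a$ acts trivially on $H_i$.
\end{prf}

\section{Neighborhoods of toral points}\label{Near}

\subsection{Second order approximation}
We fix an embedding $G\subset\SL_N$ over $F$.

\begin{lem}\label{approx}
Let $n$ be large.
Let $Y\in\tilde D$ and $(f,s)\in\cS_0$ have the same image in $D$.
Then v-locally there is $g\in G(B_e)\cap\exp(p^nY)G(B^+)$ with
\begin{equation}\label{expansion}
g=1+p^nf+p^{2n}(\tfrac12f^2+s+f_2)+O(p^{3n}),
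\end{equation}
where $f_2\in\vf\otimes B_e$ is bounded.
All bounds are uniform in $Y,f,s,n$.
\end{lem}

\begin{prf}
Lift the coefficients of $Y$ to $\cA$, and put $\gamma=\exp(p^nY)$. This is a finite sum.
Choose a bounded $f_2$ whose polar part is that of the $\vf$-component of $\frac12[Y,f]$.
Let $g_1$ be the right side of (\ref{expansion}) without the error term.
Then
\[
\gamma^{-1}g_1=1+p^n(f-Y)+p^{2n}\bigl(\tfrac12(f-Y)^2+s+f_2-\tfrac12[Y,f]\bigr)+O(p^{3n}),
\]
and the displayed terms have no pole.
So, for a fixed $k$, the matrix $g_1$ is congruent modulo $\gamma\M_N(B^+)$ to an element of $p^{3n-c}\xi^{-k}\M_N(\cA)$.
We take $k$ so that also $\gamma^{\pm1}-1\in p^{n-c}\xi^{-k}\M_N(\cA)$; then $\xi^k\M_N(B^+)\subset\gamma\M_N(B^+)$.

Let $x\in p^a\xi^{-k}\M_N(\cA)$.
Modulo $\xi^k\M_N(B^+)$ we can v-locally write $x=x'+x''$, where $x'\in\M_N(B_e)$ is $O(p^a)$ and $x''\in p^{a-c}\M_N(\cA)$.
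Then $x\equiv x'+(1-\gamma)x''$ modulo $\gamma\M_N(B^+)$, and the last term lies in $p^{a+n-c}\xi^{-k}\M_N(\cA)$.
We iterate this, passing to a limit of affinoid v-covers.
The sum of the terms $x'$ converges in the space of sections of $\mathcal O(k\infty)^{N^2}$.
We obtain $g_2=g_1+O(p^{3n})$ in $\M_N(B_e)\cap\gamma\M_N(B^+)$.
Its determinant has no pole, so it is a section of $\Q_p$, and it is close to $1$.
Hence $g_2\in\GL_N(B_e)\cap\gamma\GL_N(B^+)$.

The point $g_2^{-1}G$ of the affine variety $\GL_N/G$ has no pole either, since $\gamma\in G(B)$.
So it has coordinates in $\Q_p$.
Since $g_1$ is the expansion of $\exp(p^nf+p^{2n}(s+f_2))$ to order two in $p^n$, this point differs from the base point by $O(p^{3n})$.
The map $\GL_N\to\GL_N/G$ is smooth, so $g_2^{-1}G=g_0G$ with $g_0=1+O(p^{3n})$ in $\GL_N(\Q_p)$.
We take $g=g_2g_0$.
\end{prf}

For large $n$, the set $\exp(p^n\tilde D)$ is a subgroup of the reduction of $G'^+$ modulo $\xi^{k_0}$.
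Let $U_n\subset\Gr$ be the orbit of the origin under it.
This is a quasicompact open subset of the Schubert cell, because the unipotent group with roots $\{k_\alpha>0\}$ has an open orbit.
The stabilizer consists of the $\exp(p^nY)$ with $Y$ mapping to zero in $D$.
Filtering it by $k_\alpha$ and by powers of $\xi$, we see that both maps
\begin{equation}\label{corr}
U_n\longleftarrow\tilde D\longrightarrow D
\end{equation}
are torsors under balls of the same dimension.

\begin{lem}\label{compare}
Fix $i$ as in Proposition \ref{phase}, and $e$ with $\eta_i$ trivial on $\cH_e$.
For large $n$ there is an open $K'_n$-torsor $\Sigma_n\subset\Sht(b,b')$ over $U_n$, stable under the twisted action, on which $g=1+O(p^n)$.
Let $\cK$ be the local system on $U_n$ attached to $\Sigma_n$ and $\eta_i$.
\begin{enumerate}
\item $H_c^*(U_n,\cK)\cong H_i$, equivariantly for the twisted action of the pairs $(t,w)$ with $\tau\in T_e$.
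\item There is $Z\subset U_n$, closed in $\Gr$, with $\RG(U_n\setminus Z,\cK)=0$.
\end{enumerate}
\end{lem}

\begin{prf}
Let $g,g'$ be given by Lemma \ref{approx} for the same $Y$ and for $(f,s)$, $(f,s)(v,u)$.
Then $g^{-1}g'\in G(F)$.
By (\ref{expansion}) and the Campbell--Hausdorff formula, its logarithm has $\vf$-component $p^nv+O(p^{2n})$ and $\tf$-component $p^{2n}u+O(p^{3n})$.
So $g^{-1}g'$ lies in $K'_n$ and maps to $(v,u)$ under (\ref{quot}).
Thus the cosets $gK'_n$ form a $K'_n$-torsor over $\tilde D$, whose quotient by $K'_{n,e}$ is canonically the pullback of $\cS_0/\cH_e$.
This torsor is a section of the \'etale map $\Sht(b,b')/K'_n\to\Gr$ over $\tilde D$.
It descends to $U_n$, as the fibers of $\tilde D\to U_n$ are geometrically connected.
This defines $\Sigma_n$.
The sheaves $\cK$ and $\cG_i$ have the same pullback to $\tilde D$, and (1) follows from (\ref{corr}).

For large $n$, the group law of $\exp(p^n\tilde D)$ agrees with addition modulo $p^{k_0}\tilde D$.
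So $D^0$ corresponds under (\ref{corr}) to a finite union $U^0$ of translates of $U_{n+k_0}$ by this group.
Let $Z$ be the closure of $U^0$ in $\Gr$. It consists of the specializations of points of $U^0$.
For an algebraically closed perfectoid field $(C',C'^+)$ we have $p^{k_0}\tilde D(C',\mathcal O_{C'})\subset\tilde D(C',C'^+)$.
As $\Gr$ is separated, this gives $Z\subset U_n$.
The sets $U_n\setminus Z$ and $D^*$ have the same preimage in $\tilde D$, and (2) follows from Proposition \ref{phase} (1).
\end{prf}

\subsection{Transfer of $\theta$-vectors}

\begin{prop}\label{transfer}
Fix $j\ge j_0$ and an open neighborhood $\cN$ of $zT_{3j}$ in $\Sht(b,b')$.
There are $j'\ge j$ and $\Gamma\subset P_E$ such that eventually the following holds.
Let $\theta\in\Theta$, let $A\in D_{\text{\'et}}(\Bun_G,\Lambda)$, and let $y$ be a $(\theta,j)$-vector in a cohomology group of $i_b^*A$.
Then there is a class $\zeta\in H_c^*(\Sht(b,b'),S_{V_\lambda})$ supported in $\cN$ such that
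\begin{enumerate}
\item $\Gamma$ acts on $\zeta$ by $\lambda\circ\varphi_\theta$, and
\item $\zeta y$ is a $(\theta,j')$-vector in a cohomology group of $i_{b'}^*T_{V_\lambda}A$. In particular $\zeta y\ne0$.
\end{enumerate}
\end{prop}

\begin{prf}
Choose $i$ and $e$ as in Lemma \ref{heis} and Proposition \ref{phase}, with $T_e$ acting trivially on $H_i$.
Choose $\Gamma$ with $\rho_\lambda(\Gamma)\subset T_e$ and $H_i^\Gamma\ne0$.
Put $n=m-i$.
Eventually $\Sigma_nT_e\subset\cN$, as $\Sigma_n$ shrinks to $z$.
By Lemma \ref{heis}, the $K'_n$-span of $y$ is $\eta_i\otimes W$ for some vector space $W\ne0$.
It is stable under $T_eK'_n=T_eK_n$.

The group $K'_n$ is pro-$p$.
Hence $\cK\otimes W$ is, up to shift, a direct summand of the restriction of $\cF=q^*A\otimes S_{V_\lambda}$ to $U_n$.
Extension by zero, followed by restriction to $Z$ and projection, gives
\[
H_c^*(U_n,\cK)\otimes W\to H^*(\Gr,\cF)\to H^*(Z,\cK)\otimes W .
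\]
Here restriction to $Z$ means the cone of the extension by zero from its complement.
The composite is bijective by Lemma \ref{compare} (2).
So $H_i\otimes W$ embeds in $H^*(i_{b'}^*T_{V_\lambda}A)$.
Its image $I$ consists of the $\zeta y$ with $\zeta$ supported in $\Sigma_nT_e$, because $y$ generates $\eta_i\otimes W$.

The action of $(t,w)$ differs from the twisted action by right multiplication by $\tau$, and $T_e$ acts on $\eta_i\otimes W$ by $\theta$.
So $T_e$ acts on $I$ by $\theta$, and $I$ contains a nonzero homogeneous vector $\zeta y$ on which $\Gamma$ acts by $\theta\circ\rho_\lambda$.
The set $\Sigma_nT_e$ is $\Gamma$-stable, so we may replace $\zeta$ by its isotypic component.
By (\ref{torus}) we obtain (1).

Next we show that $I$ is stable under $K_{b',n+a}$ for some fixed large $a$.
An element $h$ of this group lies in $G'^+$ and is $1+O(p^{n+a})$.
By the Gauss decomposition in $G'^+$ attached to $\nu$, it carries the point of $U_n$ defined by $Y$ to the point defined by some $Y'=Y+O(p^a)$.
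So $h$ preserves $U_n$.
Over the image of the origin, where $Y'=O(p^a)$, Lemma \ref{approx} gives a point $g=1+O(p^{n+a})$ of $\Sigma_n$.
Then $g^{-1}h\in K_n$.
Thus the $K_n$-torsors $\Sigma_nK_n$ and $h\Sigma_nK_n$ over the connected space $U_n$ have a common point.
They coincide, and so $hI=I$.

Fix $j_1\ge\max(j_0,a-i)$.
The representation $I\otimes\hat\theta^{-1}$ of $T_eK_{b',m+j_1}$ is trivial on $T_e$, and hence on the normal subgroup which $T_e$ generates.
Fix a regular $t\in T_e$.
The map $(x,t')\mapsto txt^{-1}x^{-1}t'$ from $G_{b'}\times T$ to $G_{b'}$ is submersive at the identity.
So this normal subgroup contains $K_{b',m+j'}$ for some $j'\ge e$ independent of $m$.
This proves (2).
\end{prf}

\section{Restriction of parameters to an open subgroup of wild inertia}\label{Deep}

\begin{lem}\label{jordan}
There is a finite Galois extension $E'/F$ containing $E$ such that every semisimple parameter of $G$ maps $W_{E'}$ into a torus of $\hat G$.
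\end{lem}

\begin{prf}
The Zariski closure of the image of $W_E$ is an extension of a finite group by a torus.
It has a dense subgroup which is an increasing union of finite groups.
By the theorem of Jordan--Schur, it has a diagonalizable subgroup of bounded index.
This normalizes a maximal torus \cite[II.5.16]{SpSt}, so a further subgroup of bounded index lies in a torus.
Finally, $F$ has only finitely many extensions of bounded degree.
\end{prf}

\begin{lem}\label{rigid}
Fix $\Gamma\subset P_E$ on which $\iota$ is trivial.
For $\theta\in\Theta$ put $x_\theta(\lambda)=\lambda\circ\varphi_\theta|_\Gamma$.
Eventually the following assertions hold.
\begin{enumerate}
\item $x_\theta$ is injective on $\{|\lambda|\le R\}$, and the centralizer of $\varphi_\theta(\Gamma)$ in $\hat G$ is $\hat T$.
\item The parameters $\iota\circ\varphi_\theta$, $\theta\in\Theta$, are pairwise inequivalent.
\end{enumerate}
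\end{lem}

\begin{prf}
The image of $\Gamma$ in $\mathfrak o_E^\times$ is a fixed open subgroup.
On small units, $x_\theta(\lambda)$ is the character $\exp u\mapsto\psi(\pm p^{-2m}\operatorname{Tr}_{E/F}(uX_\theta(d\lambda)))$.
As $X$ is generic, an equality $x_\theta(\lambda)=x_{\theta'}(\lambda')$ with $|\lambda|,|\lambda'|\le R$ eventually forces $\lambda=\lambda'$.
In particular no root of $\hat G$ is trivial on $\varphi_\theta(\Gamma)$.
So an element of $\hat G$ which conjugates $\varphi_\theta|_\Gamma$ to $\varphi_{\theta'}|_\Gamma$ normalizes $\hat T$.
It fixes each $e_k$, so it lies in $\hat T$.
Both assertions follow.
\end{prf}

\begin{prop}\label{deep}
Fix $j\ge j_0$. There is $\Gamma$ such that eventually the following holds.
If $\theta\in\Theta$ and $\pi$ is irreducible with a $(\theta,j)$-vector, then $\varphi_\pi\cong\iota\circ\varphi_{\theta(\pi)}$ for a unique $\theta(\pi)\in\Theta$, and $\varphi_{\theta(\pi)}$ agrees with $\varphi_\theta$ on $\Gamma$.
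\end{prop}

\begin{prf}
By Proposition \ref{induce} we have $\pi=\cInd\kappa$.
After twisting by an unramified character of $G(F)$, we may assume that $\kappa$ has finite image.
Apply Proposition \ref{transfer} to $A_\pi$, to $b=1$, and to each $\lambda$ with $|\lambda|\le R$.
Let $\Gamma$ be contained in all the resulting groups and in $W_{E'}$, with $\iota$ trivial on it.
By Lemma \ref{jordan} we may assume $\varphi_\pi(\Gamma)\subset\hat T$.
Put $x'(\mu)=\mu\circ\varphi_\pi|_\Gamma$.

The character $x_\theta(\lambda)$ occurs in the cohomology of $T_{V_\lambda}A_\pi$.
By \S\ref{hecke} (c), it occurs in $V_\lambda\circ\varphi_\pi$.
So $x_\theta(\lambda)=x'(\sigma\lambda)$ for some weight $\sigma\lambda$ of $V_\lambda$.
By Lemma \ref{rigid}, $\sigma$ is an injective map from the finite set $\{|\lambda|\le R\}$ to itself.
Hence it is bijective, and $x'$ is injective on this set.
Since $|\sigma\lambda|\le|\lambda|$ for all $\lambda$, equality holds, and therefore $\sigma\lambda\in\Omega\lambda$.
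The injectivity of $x'$ also gives $\sigma(\lambda+\lambda')=\sigma\lambda+\sigma\lambda'$ for $|\lambda|,|\lambda'|\le R/2$.

Thus $\sigma$ is linear on the box $\{\sum n_ke_k\mid0\le n_k\le|\Omega|\}$, and at each point it agrees with an element of $\Omega$.
This box is not covered by $|\Omega|$ proper subspaces.
So $\sigma$ agrees on it with a single element of $\Omega$.
After conjugation we have $\varphi_\pi=\iota\circ\varphi_\theta$ on $\Gamma$.

The group $\Gamma$ is normal in $W_F$.
So for $w\in W_F$, the element $\varphi_\pi(w)\,\iota(\varphi_\theta(w))^{-1}$ centralizes $\varphi_\theta(\Gamma)$, and lies in $\hat T$.
It defines a cocycle trivial on $\Gamma$, and hence a character $\epsilon$ of $T(F)$ trivial on an open subgroup which depends only on $\Gamma$.
We take $\theta(\pi)=\theta\epsilon$.
Uniqueness is Lemma \ref{rigid} (2).
\end{prf}

\section{Comparison of types and parameters}\label{Twist}

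The Galois actions on the separate objects $T_VA_\pi$ do not determine the $\hat G$-conjugacy class of $\varphi_\pi$ in general.
We therefore use closed chains of toral points.

\subsection{Cycles}
A \emph{cycle} is a family $(\lambda_k,w_k)_{k=1}^l$ in $\mathcal B\times W_F$ with $\sum\lambda_k=\sum w_k\lambda_k=0$.
Given a cycle, choose toral points $z_k\in\Sht(b_{k-1},b_k)$ of type $\lambda_k$, with $b_0=1$.
Then $b_l=1$, since $B(T)$ is the group of coinvariants of $X_*(T)$.
The point $w_k(z_k)$ is toral of type $w_k\lambda_k$.
So the composites
\[
t=z_l\cdots z_1,\qquad t'=w_l(z_l)\cdots w_1(z_1)
\]
lie in $T(F)$.
Apply \S\ref{hecke} (b) to the torus $T$, with classes supported near the $z_k$.
Together with the compatibility for tori, this gives
\begin{equation}\label{cycle}
\chi(t'/t)=\prod_k(w_k\lambda_k)(\varphi_\chi(w_k))
\end{equation}
for every character $\chi$ of $T(F)$, where $\varphi_\chi$ is viewed as a cocycle.

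\begin{lem}\label{generate}
The elements $t'/t$ generate a dense subgroup of $T(F)$.
\end{lem}

\begin{prf}
Suppose that $\chi$ is trivial on all of them.
Consider the map $\Z[W_F]\otimes X_*(T)\to X_*(T)$, $w\otimes\lambda\mapsto w\lambda-\lambda$.
Any element of its kernel is a sum of terms $w\otimes(\pm e_k)$, and it becomes a cycle after adding terms with $w=1$.
By (\ref{cycle}), the character $w\otimes\lambda\mapsto(w\lambda)(\varphi_\chi(w))$ factors through this map.
Extending it to $X_*(T)$, we get an element of $\hat T$ whose coboundary is $\varphi_\chi$.
So $\chi=1$.
\end{prf}

\subsection{Twisting}

\begin{prop}\label{equivariant}
Fix a large $j$. Eventually, for $\theta\in\Theta$, for $\kappa$ as in Proposition \ref{induce}, and for any character $\chi$ of $T(F)/T_{3j}$, we have
\[
\theta(\cInd(\kappa\otimes\chi))=\theta(\cInd\kappa)\chi .
\]
\end{prop}

\begin{prf}
Put $\pi=\cInd\kappa$, $\pi_\chi=\cInd(\kappa\otimes\chi)$ and $\delta=\theta(\pi_\chi)\theta(\pi)^{-1}\chi^{-1}$.
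As $T$ is elliptic, twisting by unramified characters of $G(F)$ reduces us to the case where $\kappa$ and $\chi$ have finite image.
By Lemma \ref{exhaust} and Proposition \ref{deep}, $\delta$ is trivial on a fixed open subgroup $T^\circ$ of $T(F)$.
It is trivial on $Z(G)^\circ(F)$ by compatibility with central characters.
So its order is finite and prime to $\ell$.
By Lemma \ref{generate}, finitely many elements $t'/t$ generate $T(F)/T^\circ Z(G)^\circ(F)$.
It is therefore enough to fix one cycle and to prove that eventually $\delta(t'/t)\equiv1$ modulo $\ell$.

Let $V_k$ be the representation of $\hat G\rtimes\Gal(E/F)$ induced from $V_{\lambda_k}$.
It contains $V_{\lambda_k}$ as a $\hat G$-summand.
The vector $\iota(w_k)v_{\lambda_k}$ is extremal of weight $w_k\lambda_k$ in a conjugate summand.
By Lemma \ref{PRV}, there are invariant forms $\beta,\beta'$ on $\bigotimes V_k$ which are units on $\bigotimes v_{\lambda_k}$ and on $\bigotimes\iota(w_k)v_{\lambda_k}$, respectively.

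Choose open neighborhoods $\cN_k$ of the compact sets $z_kT_{3j}$ with the following property.
Composition maps $\prod\cN_k$ into an open set which meets $G(F)$ inside $tK_{3j}$, and maps $\prod w_k(\cN_k)$ into one which meets $G(F)$ inside $t'K_{3j}$.
Let $y$ be a $(\theta,j)$-vector in the reduction of $\kappa$.
We apply Proposition \ref{transfer} $l$ times, starting from $A_\pi$ and $y$.
We obtain $\Gamma$ and classes $\zeta_k$ supported in $\cN_k$, such that $\Gamma$ acts on $\zeta_k$ by $x_\theta(\lambda_k)$ and
\[
\zeta_l\cdots\zeta_1y\ne0 .
\]
We shrink $\Gamma$ so that Proposition \ref{deep} applies to it.
By \S\ref{hecke} (b), there are functions $h,h'$, supported in $tK_{3j}$ and $t'K_{3j}$, such that
\[
\beta(\zeta_l\cdots\zeta_1y')=hy',\qquad\beta'\bigl(w_l(\zeta_l)\cdots w_1(\zeta_1)y'\bigr)=h'y'
\]
for every vector $y'$ in every representation of $G(F)$ over $\Lambda$.

Consider the union of the components of the stack of parameters where the restriction to $\Gamma$ is conjugate to $\varphi_\theta|_\Gamma$.
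Both $A_\pi$ and $A_{\pi_\chi}$ are supported on it.
By Lemma \ref{rigid}, the $x_\theta(\lambda_k)$-isotypic summand of the bundle $V_{\lambda_k}$ is a line bundle $L_k$.
At a geometric point, normalized to agree with $\varphi_\theta$ on $\Gamma$, it is spanned by $v_{\lambda_k}$, and $w$ acts by an element of $\hat T\iota(w)$.
So $\beta$ and $\beta'\circ(w_k)_k$ both restrict to isomorphisms $\bigotimes L_k\to\mathcal O$.
Let $f$ be the invertible function with $\beta'\circ(w_k)_k=f\beta$ on $\bigotimes L_k$.
By (\ref{cycle}),
\begin{equation}\label{ratio}
f(\varphi_{\pi_\chi})/f(\varphi_\pi)=(\delta\chi)(t'/t).
\end{equation}

For $A=A_\pi$ or $A_{\pi_\chi}$, the class $\zeta_l\cdots\zeta_1y$ lies in the summand given by the action of $\bigotimes L_k$ on $A$.
On this summand $\beta$ is an isomorphism.
Hence, over $\Lambda$,
\[
\bar\pi(h)y\ne0,\qquad\bar\pi(h')y=f(\varphi_\pi)\bar\pi(h)y,\qquad\bar\pi_\chi(h')y=f(\varphi_{\pi_\chi})\bar\pi_\chi(h)y .
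\]
Now $\chi$ is also a character of $T(F)K_{3j}/K_{3j}$.
So the representations of $T(F)K_{3j}$ induced from $\kappa$ and $\kappa\otimes\chi$ differ by the twist by $\chi$.
In view of the supports of $h$ and $h'$, we get $\bar\pi_\chi(h)y=\chi(t)\bar\pi(h)y$ and $\bar\pi_\chi(h')y=\chi(t')\bar\pi(h')y$.
Thus $f(\varphi_{\pi_\chi})/f(\varphi_\pi)\equiv\chi(t'/t)$.
Comparing with (\ref{ratio}) completes the proof.
\end{prf}

\subsection{The main theorem}

\begin{thm}\label{Main1}
There is $j$ such that eventually the following assertions hold.
\begin{enumerate}
\item For each $\pi\in\Pi$ there is a unique $\theta(\pi)\in\Theta$ with $\varphi_\pi\cong\iota\circ\varphi_{\theta(\pi)}$, and $\pi\mapsto\theta(\pi)$ is a bijection $\Pi\to\Theta$.
\item Each $\pi\in\Pi$ is $\cInd_J^{G(F)}\kappa$, where $\kappa$ is as in Proposition \ref{induce} for $\theta=\theta(\pi)$. Twisting $\kappa$ by a character $\chi$ of $T(F)/T_{3j}$ multiplies $\theta(\pi)$ by $\chi$.
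\end{enumerate}
\end{thm}

\begin{prf}
By Lemma \ref{exhaust} and Proposition \ref{deep} for $j_0$, the character $\theta(\pi)$ is defined for all $\pi\in\Pi$.
Moreover there is a fixed $j$, as large as we like, such that $\theta(\pi)=\theta$ on $T_{3j}$ whenever $\pi$ has a $(\theta,j_0)$-vector.
Thus every $\pi\in\Pi$ has a $(\theta(\pi),j)$-vector, and (2) follows from Propositions \ref{induce} and \ref{equivariant}.

Let $\theta\in\Theta$.
An irreducible quotient $\pi$ of the compact induction of $\hat\theta$ from $T_{3j_0}K_{m+j_0}$ has a $(\theta,j_0)$-vector.
So $\chi=\theta\cdot\theta(\pi)^{-1}$ is trivial on $T_{3j}$, and twisting by $\chi$ shows that $\theta$ is in the image.
If $\theta(\pi)=\theta(\pi')$, the inducing representations differ by a twist $\chi$, by Proposition \ref{induce} (1).
Then $\chi=1$ by (2), and $\pi\cong\pi'$.
\end{prf}

\section{Packets, formal degrees, density}\label{Conseq}

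Let $\epsilon_1,\ldots,\epsilon_d:T\to G$ represent the $G(F)$-conjugacy classes of embeddings which are stably conjugate to the inclusion.
For each of them we set up \S\ref{Types} with the same $\tf_0$, $X$ and $\iota$.
Theorem \ref{Main1} then attaches representations $\pi_1,\ldots,\pi_d$ to each $\theta\in\Theta$.
Formal degrees are taken for the Haar measure of \cite[Correction]{HII}, which is defined by a Chevalley basis over $\bar F$ as in \cite{GG}.

\begin{thm}\label{Main2}
Eventually the following holds for $\theta\in\Theta$ and $\varphi=\iota\circ\varphi_\theta$.
\begin{enumerate}
\item The $\pi_k$ are pairwise non-isomorphic, with parameter $\varphi$. They are indexed by the characters of $S_\varphi/Z(\hat G)^{W_F}$.
\item If $G$ is semisimple, each has formal degree $|\gamma(0,\Ad\circ\varphi,\psi)|/|S_\varphi|$.
\end{enumerate}
\end{thm}

\begin{prf}
If $\pi_k\cong\pi_{k'}$, their characters of level $2m-M$ intertwine.
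As in Lemma \ref{slice}, some $g\in G(F)$ then conjugates $\epsilon_k(T)$ to $\epsilon_{k'}(T)$, and the resulting element of $\Omega$ nearly fixes $X$.
This element is trivial, so $k=k'$.
By Lemma \ref{rigid} we have $S_\varphi=\hat T^{W_F}$.
The $\epsilon_k$ are indexed by $\ker(H^1(F,T)\to H^1(F,G))$, which is dual to $\hat T^{W_F}/Z(\hat G)^{W_F}$ by \cite[Theorem 1.2]{Ko2}.
This proves (1).

By Theorem \ref{Main1} (2), no nontrivial twist fixes $\kappa$.
So $\kappa$ is irreducible on $T_{3j}K_n$, and $\dim\kappa=[\vf_0:\rf_i]^{1/2}$.
This is the volume of $p^n\vf_0$ for the measure on $\vf$ which is self-dual for $\psi(p^{-2m}X([\ ,\ ]))$.
That measure is $\Delta=\prod_\alpha|p^{-2m}X(d\alpha^\vee)|^{1/2}$ times the measure defined by the $E_\alpha$.
Hence the formal degree is
\[
\dim\kappa/\vol(J)=\Delta/\vol(T(F)).
\]
The formula of \cite{HII} is known for tori \cite[Lemma 3.5 and Correction]{HII}.
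It gives $\vol(T(F))^{-1}=|\gamma(0,\hat\tf,\psi)|/|S_\varphi|$, where $\hat\tf$ is the Lie algebra of $\hat T$.

The representation $(\Ad\circ\varphi)/\hat\tf$ is a sum, over the Galois orbits of roots $\alpha$, of representations induced from ramified characters of the fields $F_\alpha$ of definition.
On sufficiently small units, in a range independent of $m$, the character is $\exp u\mapsto\psi(\pm p^{-2m}\operatorname{Tr}_{F_\alpha/F}(uX_\theta(d\alpha^\vee)))$.
By the conductor formula for induction, the induced representation has Artin conductor $\log_p|N_{F_\alpha/F}(p^{-2m}X(d\alpha^\vee))|$, and its $L$-factor is $1$.
So $|\gamma(0,(\Ad\circ\varphi)/\hat\tf,\psi)|=\Delta$, and (2) follows.
\end{prf}

Let $G$ be semisimple, of absolute rank $s$.
A parameter $W_F\times\SL_2(\C)\to{}^LG$ is discrete if its centralizer in $\hat G$ is finite.
It has depth at most $r$ if, as a cocycle, it is trivial on the upper ramification groups of index greater than $r$.
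We count parameters up to $\hat G$-conjugacy.

\begin{cor}\label{density}
Among the discrete parameters of depth at most $r$, the proportion of those covered by Theorem \ref{Main2}, for some $T$ and $X$, tends to $1$ as $r\to\infty$.
Each elliptic maximal torus contributes a proportion bounded away from $0$.
\end{cor}

\begin{prf}
Let $\varphi$ be discrete, and let $\hat M$ be the connected centralizer of $\varphi(W_{E'})$.
By Lemma \ref{jordan}, $\hat M$ is reductive of maximal rank, and $\varphi(W_{E'})$ lies in its center.
Up to conjugacy there are finitely many possible $\hat M$.
So, for a fixed finite Galois extension $E''/F$, the group $\varphi(W_{E''})$ lies in $\hat S=Z(\hat M)^\circ$.
Modulo $\hat S$, the parameter becomes a homomorphism from $\Gal(E''/F)\times\SL_2(\C)$ to a fixed algebraic group.
These homomorphisms fall into finitely many conjugacy classes.

Hence the discrete parameters lie in finitely many families $\{\varphi_\chi\varphi_0\}$.
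Here $\varphi_0$ is fixed, and $\chi$ runs over the characters of $S(F)$, where $S$ is the torus dual to $\hat S$.
This torus is anisotropic, because $\varphi_0$ is discrete.
By class field theory and the smoothness of the norm map, the depth of $\varphi_\chi\varphi_0$ differs from the level of $\chi$ by a bounded amount.
So a family has $O(p^{r\dim S})$ members of depth at most $r$.

Suppose $\dim S=s$.
Then $\hat S$ is a maximal torus, and $S$ embeds as an elliptic maximal torus $T$ of $G$ by \cite[Corollary 2.2]{Ko1} and \cite[\S10]{Ko2}.
The family consists of the $\iota\circ\varphi_\theta$.
The restrictions to $T_0$ of the characters of $T(F)/T_r$ are equidistributed over $\tf_0^*/p^r\tf_0^*$.
The generic elements form an open subset of $\tf_0^*$ of full measure.
For $\varepsilon>0$, we can cover all but a proportion $\varepsilon$ of $\tf_0^*$ by finitely many cosets $X+p^M\tf_0^*$, to each of which Theorem \ref{Main2} applies for all large $r$.
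So only $o(p^{rs})$ members of the family of depth at most $r$ are left out.

Finally, $G$ has an elliptic maximal torus.
By Lemma \ref{rigid} (2), each such torus gives at least a constant times $p^{rs}$ inequivalent parameters of depth at most $r$ covered by Theorem \ref{Main2}.
Both assertions follow.
\end{prf}

\end{document}
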